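# The hypersurfaces with locally symmetric moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of smooth hypersurfaces of degree $d\ge3$ in $\mathbb P^n$, $n\ge2$, is uniformized by a bounded symmetric domain in the seven known cases and in no others. The uniformization is not assumed to be arithmetic or of geometric origin. The proof classifies the low-dimensional projective representations of the fundamental group of the space of smooth hypersurfaces. It also gives the global rigidity of the intermediate Jacobian of cubic threefolds.

## 1. Introduction

Fix $n\ge2$ and $d\ge3$. Let $\hat U$ be the space of complex forms of degree $d$ in $n+1$ variables that define smooth hypersurfaces. Then $U=\hat U/\mathbb C^*$ is the complement of the irreducible discriminant $\Delta$ in a projective space. Put
$$\pi=\pi_1(U),\qquad M=U/\mathrm{PGL}_{n+1},\qquad N=\dim M,\qquad \kappa=(n-1)(d-2).$$

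Let $D$ be a bounded symmetric domain of positive dimension, possibly reducible. A *period map* is a holomorphic map $f$ from the universal cover of $U$ to $D$, equivariant for some homomorphism $\rho:\pi\to\operatorname{Aut}(D)$. Every holomorphic map of orbifolds $M\to\Gamma\backslash D$ gives one. We call $f$ *dominant* if it is submersive somewhere. We call it a *uniformization* if $\rho(\pi)$ lies in a discrete group $\Gamma$ and $M\to\Gamma\backslash D$ is an open embedding.

Dolgachev, van Geemen and Kondō [DGK] begin their paper with the "remarkable cases" in which a moduli space can be constructed both by invariant theory and by periods. For hypersurfaces of positive dimension, seven are known.

| $(n,d)$ | Hypersurfaces | Domain |
|---|---|---|
| $(2,3)$ | plane cubics | disc |
| $(2,4)$ | plane quartics | Siegel space; also a ball [Kon] |
| $(2,6)$, $(3,4)$ | plane sextics, quartic surfaces | type IV [PS] |
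| $(3,3)$ | cubic surfaces | ball [ACT1, DGK] |
| $(4,3)$ | cubic threefolds | ball [ACT2, LS] |
| $(5,3)$ | cubic fourfolds | type IV [Vo] |

Cubic surfaces have no periods of their own. Their uniformization uses auxiliary cubic threefolds or K3 surfaces. So the Hodge numbers of a hypersurface do not by themselves rule out further examples. We show that the list is complete.

**Theorem 1.**

1. *A dominant period map exists if and only if $\kappa\le4$, that is, in the seven cases above and for plane quintics.*
2. *If $\kappa=3$ or $4$, it is unique up to isomorphism of the domain.*
3. *For plane quintics its monodromy is not discrete.*

*Hence $M$ has a uniformization exactly in the seven cases of the table. The uniformization is unique for plane sextics, quartic surfaces, cubic threefolds and cubic fourfolds.*

The main step is a classification of local systems. The cohomology $H^n(\{F=1\},\mathbb C)$, for $F\in\hat U$, splits under the scalar action of $\mu_d$ into local systems $H_\zeta$, $\zeta\in\mu_d$. Here $H_1$ is the primitive cohomology of the hypersurface. The others are the eigenspaces of its $d$-fold cyclic cover, studied by Carlson and Toledo [CT]. Each defines a projective representation $\mathbb P(H_\zeta)$ of $\pi$. Their ranks are
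$$b=\frac{(d-1)^{n+1}+(-1)^n}{d}\quad(\zeta\ne1),\qquad b-(-1)^n\quad(\zeta=1).$$
Let $m$ be the smaller of these two numbers.

**Theorem 2.** *Let $\kappa\ge3$. The irreducible complex projective representations of $\pi$ of dimension $r$, with $1<r<(d-1)^n$, are exactly the $d$ representations $\mathbb P(H_\zeta)$.*

The hypothesis excludes only plane cubics, plane quartics and cubic surfaces.

**Theorem 3.** *Consider plane curves of degree $d\ge5$, cubic threefolds, quartic threefolds or cubic fivefolds. Let $g_0$ be the dimension of the (intermediate) Jacobian $J(X)$. Every nonconstant holomorphic map of orbifolds $M\to\mathcal A_g$ with $g\le g_0$ has $g=g_0$ and sends $X$ to $J(X)$.*

**Previous work.** The negative results that I know concern a specified variation of Hodge structure, as in [CT] and [SXZ], or ball quotient compactifications of point configurations [NB]. Low-dimensional representations were classified for braid groups by Formanek [Fo] and Sysoeva [Sy], and for mapping class groups by Franks–Handel [FH] and Korkmaz [Kor]. We borrow from these works the use of commuting subgroups and of the images of the operators $t-1$.

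Theorem 3 answers, for these families, Farb's question on the uniqueness of Jacobians [Fa, §4.1], and follows his strategy of first classifying representations. Ding, Si and Sun [DSS] recently proved uniqueness within the homotopy class of $J$. They singled out the remaining homotopy classes for cubic threefolds as an open problem.

**Standard facts.** Put $a=d-1$. For $z\in\mathbb C^*$, let $\nu(z)$ be the number of $n$-tuples in $\mu_d\setminus\{1\}$ with product $z$. Then $\nu(z)\le a^{n-1}$. For $z\in\mu_d\setminus\{1\}$ we have $\nu(z)=(a^n-(-1)^n)/d$, and $\nu(1)$ exceeds this by $(-1)^n$. We use the following results of Picard–Lefschetz, Pham and Griffiths; see [CT].

* **(H1)** With a suitable labelling of the eigenspaces, a meridian of $\Delta$ acts on $H_\zeta$ by an operator $T$ with $\operatorname{rank}(T-1)\le1$ and $\det T=(-1)^n\zeta$.
* **(H2)** For the Fermat form, $H^n(\{F=1\})$ is the multiplicity-free sum of the characters of $\mu_d^{n+1}$ that are nontrivial on every factor. Hence $\operatorname{rank}H_\zeta=a^n-\nu(\zeta)$.
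* **(H3)** Write $(1+t+\dots+t^{d-2})^{n+1}=\sum c_jt^j$, so that $c_d=N$. The $H_\zeta$ are polarized complex variations of Hodge structure. Their sequences of Hodge numbers are $(c_j,c_{j+d},c_{j+2d},\dots)$, for $0\le j<d$. The derivative of their period maps is multiplication in the Jacobian ring.

We also use two facts about the braid group $\mathrm{Br}_{k+1}$ for $k\ge5$. Its commutator subgroup is perfect [GL], and its irreducible representations of dimension less than $k-1$ are one-dimensional [Fo].

## 2. A group that surjects onto $\pi$

Assume $\kappa\ge3$ throughout §§2–5. Put
$$R=16\ \ (\kappa=3),\qquad R=32\ \ (\kappa=4),\qquad R=\max(64,a^n)\ \ (\kappa\ge5).$$
In every case $R\ge a^n$.

Let $I=\{1,\dots,a\}^n$. Write $i\prec j$ if $j-i$ is a nonzero element of $\{0,1\}^n$, and join $i$ and $j$ by an edge in that case. The clique complex of this graph is the standard triangulation of the cube $[1,a]^n$, so it is simply connected.

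Let $B=B(n,a)$ have generators $t_i$, $i\in I$, and relations

* $t_it_j=t_jt_i$ if $i,j$ are not adjacent;
* $t_it_jt_i=t_jt_it_j$ if they are adjacent;
* $t_it_jt_kt_i=t_jt_kt_it_j$ for every triangle $i\prec j\prec k$, $i\prec k$.

By Lönne's presentation of $\pi$ [Lö], **there is a surjection $B\to\pi$ sending each $t_i$ to a meridian.** We do not need his remaining relations.

We often identify vertices with generators. When $a=2$, we identify $i$ with the subset $\{l:i_l=2\}$ of $[n]=\{1,\dots,n\}$. Then $\prec$ is strict inclusion, and we write $134$ for $\{1,3,4\}$.

Let $I_+,I_0,I_-$ be defined by $i_1>i_2$, $i_1=i_2$ and $i_1<i_2$. Each is connected, and no edge joins $I_+$ to $I_-$.

Given the braid relations, the relation for a triangle $(\alpha,\beta,\gamma)=(t_i,t_j,t_k)$ says that
$$\alpha\ \text{ commutes with }\ \beta\gamma\beta^{-1}.\tag{1}$$
Conjugating this pair by $\beta^{-1}$ gives $(\alpha\beta\alpha^{-1},\gamma)$. So (1) is invariant under cyclic permutation of the triangle.

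Call a pair of elements of $B$ *orthogonal* if it is simultaneously conjugate to a pair of distinct nonadjacent generators.

**Lemma 4.**

(a) *If $X\subset I$ is connected, all ordered edges of $X$ are simultaneously conjugate in $\langle X\rangle$.*

(b) *All ordered orthogonal pairs are simultaneously conjugate in $B$.*

(c) *The pair in (1) is orthogonal.*

*Proof.* (a) Conjugation by $\alpha\beta\alpha$ reverses an edge $(\alpha,\beta)$. For an induced path $\alpha,\beta,\gamma$, conjugation by $\alpha\beta\gamma$ takes $(\alpha,\beta)$ to $(\beta,\gamma)$. For a triangle, conjugation by $\alpha\beta\gamma\alpha=\beta\gamma\alpha\beta=\gamma\alpha\beta\gamma$ permutes the vertices cyclically.

(b) We use the following move. If $s,s'$ are adjacent and both commute with $u$, then $(s,u)$ and $(s',u)$ are conjugate.

Let $i,j$ be distinct and nonadjacent, ordered so that $w=j-i$ has $w_1\ge w_2$. Let $\mathbf e_l$ denote the coordinate vectors. If $w+\mathbf e_1$ or $w-\mathbf e_2$ lay in $\pm\{0,1\}^n$, then $w_1=w_2$ and $w$ would lie there too. So we may increase $j_1$ and $i_2$, and decrease $j_2$ and $i_1$, until $j\in I_+$ and $i\in I_-$. Since $I_\pm$ are connected, all pairs are conjugate up to order. The half twist of an induced path with three vertices exchanges its ends, which deals with the order.

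(c) Suppose some vertex $w$ outside the triangle is adjacent to exactly one of its vertices, say $\alpha$ by cyclic symmetry. Then $(\alpha,\beta\gamma\beta^{-1})$ is conjugate to $(w,\beta\gamma\beta^{-1})$, and hence to $(w,\gamma)$.

If $a\ge3$, choose $l$ with $j_l=i_l+1$. One of $i-\mathbf e_l$ and $j+\mathbf e_l$ lies in $I$, and it serves as $w$.

If $a=2$, take $w=i\cup\{l\}$ with $l\notin k$, or $w=k\setminus\{l\}$ with $l\in i$. This leaves the triangles $(\emptyset,j,[n])$. For these, either $[n]$ can be replaced by a set strictly between $j$ and $[n]$, or $\emptyset$ by a set strictly between $\emptyset$ and $j$. By (1) and the move in (b), this does not change the conjugacy class of the pair. ∎

Part (a) has two consequences. First, a quotient of $B$ in which two adjacent generators coincide is cyclic. Second, in a representation $V$, write $y_e=s-s'$ for an edge $e=(s,s')$. Then:

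> **(P)** Let $X\subset I$ be connected, and let $Y\in\operatorname{End}V$ commute with $X$. If $Yy_e=0$ for one edge $e$ of $X$, then $Y(s-s')=0$ for all $s,s'\in X$.

## 3. Commuting subgroups

A *chain* of length $k$ is a sequence of $k$ elements satisfying the standard relations of $\mathrm{Br}_{k+1}$. The *basic cases* are $n=2$ and $(n,a)=(3,3),(4,2),(5,2)$. In these cases put $k=2a-3,\ 7,\ 5,\ 7$ respectively, and $h=(k+1)/2$. Then
$$k\ge5,\qquad (k-1)^2\ge R,\qquad 2^{h+1}\ge R.\tag{2}$$

**Lemma 5.** *In each basic case $B$ contains two chains of length $k$ that commute with each other. One contains an edge of $I_+$, the other contains an edge of $I_-$, and each contains two nonadjacent generators.*

*Proof.* Suppose $s_1,\dots,s_l$ is an induced path and a vertex $w$ is adjacent to $s_j$ and $s_{j+1}$ only. By (1), for a suitable sign,
$$s_1,\dots,s_j,\ w,\ w^{\pm1}s_{j+1}w^{\mp1},\ s_{j+2},\dots,s_l$$
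is a chain. Call this *inserting* $w$.

For $n=2$, insert $(1,a)$ into the path $(1,2),\dots,(1,a-1),(2,a),\dots,(a-1,a)$ in $I_-$. Use the mirror image in $I_+$.

For $(n,a)=(3,3)$, insert $(3,1)$ into the path $(1,3),(1,2),(1,1),(2,1),(3,2),(3,3)$. Do this in each of the layers $i_3=1$ and $i_3=3$.

For $(n,a)=(5,2)$, use the induced paths
$$123,\,13,\,134,\,14,\,124,\,24,\,234\qquad\text{and}\qquad 15,\,125,\,25,\,235,\,35,\,345,\,45.$$

For $(n,a)=(4,2)$, let $\bar l=[4]\setminus\{l\}$ and put
$$u_l=t_{\bar l}\,t_{1234}\,t_{\bar l}^{-1}=t_{1234}^{-1}\,t_{\bar l}\,t_{1234},\qquad g_l=u_lt_lu_l^{-1}.$$
The second expression shows that the $u_l$ commute with each other. By (1), $u_l$ commutes with $t_S$ for $S\subsetneq\bar l$. If $|S|=2$ and $l\in S$, then $(t_l,t_S,u_l)$ is the conjugate of the triangle $(t_l,t_S,t_{1234})$ by $t_{\bar l}$. So $g_l$ commutes with $t_S$ and satisfies the braid relation with $t_l$. The required chains are
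$$g_1,\,t_1,\,t_{13},\,t_3,\,g_3\qquad\text{and}\qquad g_2,\,t_2,\,t_{24},\,t_4,\,g_4.\qquad∎$$

Conjugating inside the two braid groups shows that consecutive members of these chains are conjugate to an edge, and that all other pairs of distinct members are orthogonal.

In every non-basic case, $I$ contains two disjoint copies of the graph for some $(n',a)$ that still has $\kappa\ge3$, with no edge between them. For $a\ge3$ take $n'=n-1$ and the layers $i_n=1$ and $i_n=a$. For $a=2$ take $n'=n-2$ and the sets $I_\pm$. One copy contains an edge of $I_+$, the other contains an edge of $I_-$, and
$$(a^{n'}/2)^2\ge a^n=R.\tag{3}$$

By induction, $B$ always contains two commuting chains of length at least 5, each containing an edge. It follows that **the commutator subgroup $B'$ is perfect**. Indeed, $B'$ is normally generated by $s's^{-1}$ for any edge $(s,s')$, and this element lies in the perfect commutator subgroup of a chain.

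## 4. Linear representations of $B$

For $q\in\mathbb C^*$ define a matrix $G$ indexed by $I$:
$$G_{ii}=q-1,\qquad G_{ij}=-1\ \text{ and }\ G_{ji}=q\quad(i\prec j),$$
with all other entries zero. Let $V_q=\mathbb C^I/\ker G$, with the operators $t_iv_j=v_j+G_{ij}v_i$ on the images $v_j$ of the basis vectors.

We have $G=qS^{T}-S$, where $S=S_1^{\otimes n}$ and $S_1$ is the upper unipotent Jordan block of size $a$. The recursion for tridiagonal determinants gives
$$\det(qS_1^T-S_1)=\frac{q^d-(-1)^d}{q+1}.$$
So $(S_1^T)^{-1}S_1$ has the simple eigenvalues $-\xi$, for $\xi\in\mu_d\setminus\{1\}$. Therefore
$$\dim V_q=a^n-\nu\big((-1)^nq\big)\ge a^n/2.\tag{4}$$

**Proposition 6.** *Let $V$ be an irreducible representation of $B$ with $1<\dim V<R$. After all generators are multiplied by a common scalar, $V\cong V_q$ for some $q$.*

The proof is by induction on $n$ and takes five steps.

### Step 1. Differences from $I_+$ and $I_-$ annihilate each other

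We claim that
$$(s-s')(t-t')=0\quad\text{on }V,\qquad s,s'\in I_+,\quad t,t'\in I_-.\tag{5}$$

Let $A_1,A_2$ be the commuting subgroups generated by the two chains or the two subgraphs of §3. Their commutator subgroups are perfect. Their irreducible representations of dimension greater than one have dimension at least $\sqrt R$. In the basic cases this follows from Formanek's theorem and (2). In the other cases it follows from induction, (3) and (4).

Let $J_l$ be the augmentation ideal of $\mathbb C[A_l']$. Perfectness gives $J_l^2=J_l$. So the $A_1\times A_2$-module $W=J_1J_2V$ satisfies $J_1W=J_2W=W$.

If $W\ne0$, it has a simple quotient $W_1\otimes W_2$ with $J_lW_l=W_l$. Neither factor is one-dimensional, so $\dim V\ge R$, a contradiction.

Thus $W=0$, and $y_ey_f=0$ for some edges $e\subset I_+$ and $f\subset I_-$. Two applications of (P) give (5).

### Step 2. A convenient generating set

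We construct $p\in I_+$, $p'\in I_-$, and a set $Z\subset B$ commuting with $t_p$ and $t_{p'}$, such that:

1. $I_+\cup I_-\cup Z$ generates $B$;
2. $Z$ contains elements $z_\pm$ conjugate, within $\langle I_\pm\rangle$, to a generator in $I_\pm$;
3. $(t_p-t_{p'})(z-z')=0$ on $V$ for all $z,z'\in Z$.

We first choose connected sets $C,\Pi\subset I$ and edges $e\subset C$, $f\subset\Pi\cap I_-$.

*If $a\ge3$,* put
$$p=(a,1,1,\dots,1),\qquad p'=(1,a,1,\dots,1),$$
$$z_+=(2,1,a,\dots,a),\qquad z_-=(1,2,a,\dots,a).$$
Let $C=I_0\cup\{z_+,z_-\}$ and $\Pi=\{(j,l,1,\dots,1):\max(j,l)=a\}$. Let $e$ join $(1,1,a,\dots,a)$ to $z_+$, and let $f$ join $p'$ to $(2,a,1,\dots,1)$.

*If $a=2$,* put $p=\{1\}$ and $p'=\{2\}$. Let $C$ consist of the nonempty subsets of $\{3,\dots,n\}$. Let $\Pi=\{1,12,2,23\}$, $e=(4,34)$ and $f=(2,23)$.

In both cases $p,p'\in\Pi$ and $I_+\cup e$ is connected. There are no edges between $f$ and $I_+\cup e$, between $e$ and $\Pi$, or between $\{p,p'\}$ and $C$. For $a\ge3$ this uses that $a\ge4$ or $n\ge3$.

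Start from (5) and apply (P) to $I_+\cup e$, then to $\Pi$, then to $C$. We get in turn
$$y_fy_e=0,\qquad y_e(t_p-t_{p'})=0,\qquad (t_p-t_{p'})(z-z')=0\quad(z,z'\in C).$$
For $a\ge3$ we can therefore take $Z=C$.

For $a=2$, let $Z$ consist of $C$ and the elements
$$t_{12}t_St_{12}^{-1}\quad(S=\emptyset\text{ or }S\supsetneq12),\qquad (t_{13}t_{23})\,t_\emptyset\,(t_{13}t_{23})^{-1},$$
$$z_+=t_{13}t_{134}t_{13}^{-1},\qquad z_-=t_{23}t_{234}t_{23}^{-1}.$$
They commute with $t_1$ and $t_2$ by (1). Together with $I_\pm$ they generate $t_\emptyset$. They then generate $t_{12}$, because $t_{12}t_\emptyset t_{12}^{-1}=t_\emptyset^{-1}t_{12}t_\emptyset$, and hence all of $B$.

It remains to check property 3. Each new element has the form $gt_Sg^{-1}$, where $g$ commutes with a connected set $C'$ such that $e\subset C'\subset C$ and $S$ has a neighbour in $C'$. Take $C'=C$ if $g=t_{12}$, and $C'=e$ otherwise. Now apply (P) to $C'\cup\{S\}$ and the operator $g^{-1}(t_1-t_2)g$.

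### Step 3. Normalization

We claim that, after rescaling,
$$(s-1)(t-1)=0\quad\text{for every orthogonal pair }(s,t).\tag{6}$$

Consider the sets of operators
$$\mathcal Y_\pm=\{s-z_\pm:s\in I_\pm\},\qquad \mathcal Y_0=\{z-z':z,z'\in Z\}.$$
Their union $\mathcal Y$ spans all differences of elements of $I_+\cup I_-\cup Z$. By (5) and property 2, $\mathcal Y_+\mathcal Y_-=\mathcal Y_-\mathcal Y_+=0$.

Put $P_y=t_{p'}$ for $y\in\mathcal Y_+$ and $P_y=t_p$ for $y\in\mathcal Y_-$. For $y\in\mathcal Y_0$ allow either choice; the two agree on $yV$ by property 3. In all cases $P_y$ commutes with $y$. Since $\dim V>1$, some $y$ is nonzero. So we can choose $\lambda\ne0$ such that the spaces
$$K_y=\{v\in yV:P_yv=\lambda v\}$$
are not all zero.

For $y,y'\in\mathcal Y$, either $y'y=0$ or we may take $P_y=P_{y'}$. Hence $y'K_y\subset K_{y'}$. For $s\in I_+\cup I_-\cup Z$ and $v\in K_y$ we have $sv=(s-P_y)v+\lambda v$. So $\sum K_y$ is invariant, and therefore equals $V$. It follows that $yV\subset K_y$, that is, $(P_y-\lambda)y=0$ for all $y$. Rescale so that $\lambda=1$.

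The operator $E=(t_p-1)(t_{p'}-1)$ now equals $(t_p-1)(s-1)$ for every $s\in I_-\cup Z$, so it commutes with every such $s$. By symmetry it commutes with $I_+$. Hence it is a scalar.

If $E\neq0$, then $t_p-1$ is invertible, so all generators in $I_-$ act equally and the image of $B$ is cyclic. This is impossible. So $E=0$, and Lemma 4(b) gives (6).

### Step 4. A Temperley–Lieb relation

Write $x_s=s-1$ and $L_s=x_sV$. For an edge $e=(s,t)$, the braid relation says that
$$w_e:=sx_s+x_sx_tx_s=tx_t+x_tx_sx_t.$$
We show that $w_e=0$. Its image $W_e$ lies in $L_s\cap L_t$. By (6), $W_e$ is fixed pointwise by every element orthogonal to $s$ or to $t$.

The graph has a vertex $c$ with three pairwise nonadjacent neighbours $\alpha,\beta,\gamma$. For $a=2$ take $\emptyset$ and $1,2,3$. For $a\ge3$ take $(2,2)$ and $(1,1),(2,3),(3,2)$, with the other coordinates fixed.

Let $v\in W_{(\alpha,c)}$. It is fixed by $\beta$ and $\gamma$. Conjugation by $\alpha c\beta$ takes $(\alpha,c)$ to $(c,\beta)$. So $\alpha cv=\alpha c\beta v$ lies in $W_{(c,\beta)}$, and is fixed by $\alpha$ and $\gamma$. Hence $cv=\alpha cv$, and this vector is fixed by $\gamma$. Then
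$$cv=\gamma c\gamma v=c\gamma cv=c^2v.$$
So $cv=v$, and $\alpha v=v$. By Lemma 4(a), every $W_e$ is fixed by both ends of $e$.

Finally, let $(s,t,u)$ be a cyclically ordered triangle containing $e=(s,t)$. By Lemma 4(c), $tut^{-1}$ fixes $W_e$, so $u$ does too. Thus all generators fix $W_e$, and $W_e=0$. We have proved
$$x_sx_tx_s=-s\,x_s\qquad(s,t\text{ adjacent}).\tag{7}$$

### Step 5. Identification

For adjacent $i,j$ let $\phi_{ij}:L_j\to L_i$ be the restriction of $-x_i$. By (7), $\phi_{ij}\phi_{ji}=-t_i|_{L_i}$, so these maps are isomorphisms.

For a triangle $i\prec j\prec k$, Lemma 4(c) and (6) give $x_it_jx_k=0$. This says that $\phi_{ik}=\phi_{ij}\phi_{jk}$. Since the clique complex is simply connected, we can identify all the $L_i$ with one space $L\neq0$ so that $\phi_{ij}=1$ whenever $i\prec j$.

Then $-\phi_{ji}=t_i|_{L_i}=t_j|_{L_j}$ for $i\prec j$. This is one operator on $L$, independent of the edge. Choose an eigenvector, with eigenvalue $q$, and let $v_i\in L_i$ be its copies. Using (6) for nonadjacent pairs, we get $x_iv_j=G_{ij}v_i$ for all $i,j$.

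By irreducibility the $v_i$ span $V$. A vector $\sum\xi_jv_j$ is zero exactly when every $x_i$ kills it, that is, when $G\xi=0$. Hence $V\cong V_q$. ∎

## 5. Proof of Theorem 2

**Lemma 7.** *Every homomorphism $B\to\mathrm{PGL}_r(\mathbb C)$ with $r<R$ lifts to $\mathrm{GL}_r(\mathbb C)$.*

*Proof.* The lifts of an orthogonal pair have a scalar commutator $\varepsilon$. By Lemma 4(b) it is the same for all ordered orthogonal pairs. In particular $\varepsilon=\pm1$.

*Suppose $\varepsilon=-1$.* If $2h$ invertible operators on $\mathbb C^r$ anticommute pairwise, then $2^h$ divides $r$, because each composition factor is a simple Clifford module.

In a basic case, the members in odd position of the two chains give $2h$ pairwise orthogonal elements, and $2^h\ge a^n/2$ by (2). In a non-basic case, take inductively the union of such sets from the two subgraphs. This doubles $h$, so $2^h\ge R$ by (3), contradicting $r<R$.

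So we are in a basic case, and (2) forces $r=2^h$. The lifts $\gamma_1,\dots,\gamma_{2h}$ of the members in odd position then generate the full matrix algebra, and their squares are scalar. By conjugacy, we can normalize the lifts of all chain members to have square $1$. Put $\omega=\gamma_1\cdots\gamma_{2h}$. It anticommutes with every $\gamma_i$.

Let $u$ lift a member in even position, with neighbours $\gamma,\gamma'$. It anticommutes with all the other $\gamma_i$. Expanding it in Clifford monomials gives
$$u=v+c\,\gamma\gamma'\omega,\qquad v\in\operatorname{span}(\gamma,\gamma',\omega),\quad c\in\mathbb C.$$
The two summands commute and have scalar squares, so $u^2=1$ forces $c=0$ or $v=0$. If $v=0$, then $u$ commutes with $\gamma$, and the braid relation makes them proportional. The image of $B$ would then be cyclic, contradicting $\varepsilon=-1$. So $c=0$.

Thus all $2k=4h-2$ lifts lie in $\operatorname{span}(\gamma_1,\dots,\gamma_{2h},\omega)$. On this space the anticommutator is a scalar-valued bilinear form. Consecutive lifts $u,\gamma$ are linearly independent. If $u\gamma+\gamma u=\theta$, then $u\gamma u=\theta u-\gamma$ is proportional to $\gamma u\gamma=\theta\gamma-u$, so $\theta=\pm1$. Up to signs, the Gram matrix of the lifts is therefore the Cartan matrix of $A_k\oplus A_k$, which is nonsingular. This gives $4h-2\le2h+1$, a contradiction.

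*Hence $\varepsilon=1$.* A lift of one end of an edge determines a unique lift of the other end satisfying the braid relation. In a triangle, choose lifts $\alpha,\beta,\gamma$ satisfying the braid relations for $(\alpha,\beta)$ and $(\beta,\gamma)$. By Lemma 4(c), $\alpha$ commutes with $\beta\gamma\beta^{-1}$. Conjugation by this element takes $(\alpha,\beta)$ to $(\alpha,\gamma)$, so the third braid relation holds too.

Since the clique complex is simply connected, we can choose lifts satisfying all braid relations at once. The other relations hold because $\varepsilon=1$. ∎

*Proof of Theorem 2.* The group $\pi_1(\hat U)$ is a central extension of $\pi$ by $\mathbb Z$. The winding number of the discriminant is injective on this $\mathbb Z$ and equals $1$ on meridians. The relations of $B$ are homogeneous, so $B\to\pi$ lifts to $\pi_1(\hat U)$, with generators going to meridians. The image is normal and contains a meridian, so the lift is surjective.

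We first show that $H_\zeta\cong V_q$ for $q=(-1)^n\zeta$. Suppose all composition factors of $H_\zeta$ were one-dimensional. The perfect group $B'$ would then act trivially, and by (H1) the monodromy would have a nonzero fixed vector. But by (H2), the loop $e^{i\theta}x_0^d+x_1^d+\dots+x_n^d$ has none.

So some composition factor has dimension greater than one. By Proposition 6 it is a scalar twist of some $V_q$. By (H1) the scalar is $1$ and $q=(-1)^n\zeta$. By (4) and (H2), this factor is all of $H_\zeta$. The eigenvalues of a meridian distinguish the $d$ projective representations.

Now take an irreducible projective representation of $\pi$ with $1<r<a^n$. By Lemma 7 and Proposition 6 it is $\mathbb P(V_q)$ for some $q$. By (4), $r<a^n$ forces $(-1)^nq\in\mu_d$. ∎

## 6. Proof of Theorem 1

We use three standard properties of polarized complex variations of Hodge structure on a smooth quasi-projective variety [De, §1; SS]:

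* the monodromy is semisimple;
* the Hodge components of a flat section are flat;
* an irreducible local system carries at most one such variation, up to a shift of the grading.

Existence in the seven cases is known. For plane quintics, (H3) gives a variation with Hodge numbers $(1,12)$. Its period map to the 12-dimensional ball is submersive, since its derivative is multiplication on the degree 0 part of the Jacobian ring.

From now on let $\kappa\ge3$, and let $(f,\rho)$ be a dominant period map to $D$.

### 6.1. First constraints

Bounded holomorphic functions on $\mathrm{SL}_{n+1}(\mathbb C)$ are constant. So $f$ is constant on its orbits, and $\dim D\le N$.

By (H3) with $j=0$, some $H_\zeta$ has rank at least $1+N+c_{2d}$. The ranks are $m$ and $m+1$, and $\nu\ge3$ on $\mu_d$. Hence
$$N+c_{2d}\le m,\qquad N+2<a^n.\tag{8}$$

The Zariski closure of $\rho(\pi)$ contains $\operatorname{Aut}(D)^0$. To see this, consider the adjoint variation $\mathfrak g=\mathfrak g^{-1,1}\oplus\mathfrak g^{0,0}\oplus\mathfrak g^{1,-1}$. The closure is reductive, so its Lie algebra is the annihilator of the invariant tensors. The Hodge components of these tensors are flat, so the Higgs field kills them. By dominance, the Lie algebra therefore contains $\mathfrak g^{-1,1}$. It also contains the conjugate space, and the two generate $\mathfrak g$.

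### 6.2. The components of $\operatorname{Aut}(D)$

**Lemma 8.** *The group $\rho(\pi)$ preserves each irreducible factor of $D$. On a factor of type $\mathrm I_{p,p}$ with $p\ge3$, it acts through the identity component.*

*Proof.* There are at most $N\le m$ factors. So the constituents of the permutation representation on them have dimension less than $m$. By Theorem 2 they are one-dimensional, and $\pi$ permutes the factors through a cyclic group. After projecting to one orbit, we must exclude two situations.

(i) $D=D_0^\ell$ with $\ell\ge2$, and a meridian permutes the factors cyclically. Put $j=1$.

(ii) $D=\mathrm I_{p,p}$ with $p\ge3$, and a meridian lies outside the identity component. Put $j=\ell=2$.

Let $\mathcal F=f^*\Omega^1_D$, a Hermitian bundle on $U$. On the associated cyclic cover of degree $\ell$ there is a splitting
$$\Lambda^j\mathcal F=\mathcal F_1\oplus\dots\oplus\mathcal F_\ell,$$
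whose summands have the same rank $e$ and are permuted cyclically. In (ii) it comes from
$$\Lambda^2(A\otimes A')=(S^2A\otimes\Lambda^2A')\oplus(\Lambda^2A\otimes S^2A'),$$
where $A\otimes A'$ is the cotangent space of $D$. The curvature of each $\det\mathcal F_i$ is the pullback of a positive multiple of the Bergman form of a factor. So it is semipositive.

Take a general line $\mathbb L$, meeting $\Delta$ transversally in $\delta$ points. Let $\varphi:\mathcal C\to\mathbb L$ be the cyclic cover, which is totally ramified over these points. Put
$$\mathcal E=\varphi^*\big(\Omega^1_{\mathbb P}(\log\Delta)|_{\mathbb L}\big),$$
where $\mathbb P$ is the ambient projective space of $U$. The bundle $\Omega^1_{\mathbb P}|_{\mathbb L}$ is a sum of negative line bundles, and its pullback has colength $\ell\delta$ in $\mathcal E$. So every nonzero subbundle of $\mathcal E$ has degree less than $\ell\delta$.

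By dominance, $df^*:\mathcal F\to\mathcal E$ is generically injective. By the Schwarz lemma it is bounded near the punctures, for a smooth metric on $\mathcal E$. The same lemma bounds the curvature of $\det\mathcal F_i$ by the Poincaré form. So $\det\mathcal F_i$ has a generator of polynomial growth at each puncture [Si, §10], and the image of this generator is meromorphic. The image of $\mathcal F_i$ therefore extends to a subbundle $\overline{\mathcal F}_i\subset\Lambda^j\mathcal E$. In the same way we obtain $\overline{\mathcal F}\subset\mathcal E$.

Let $\sigma$ be a local generator of $\det\overline{\mathcal F}_i$. Since $df^*$ is bounded, the norm of $\sigma$ in the metric of $\det\mathcal F_i$ is bounded below. Thus $-\log\|\sigma\|$ is bounded above and subharmonic off finitely many points, so it extends subharmonically. Hence $\deg\overline{\mathcal F}_i\ge0$.

At a ramification point the deck group acts trivially on the fibre of $\mathcal E$. So all the $\overline{\mathcal F}_i$ have the same fibre there. The determinant of $\bigoplus\overline{\mathcal F}_i\to\Lambda^j\overline{\mathcal F}$ therefore vanishes to order at least $e(\ell-1)$ at $\delta$ points. This gives
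$$e(\ell-1)\delta\le\deg\Lambda^j\overline{\mathcal F}=\frac{je\ell}{\dim D}\deg\overline{\mathcal F}<\frac{je\ell^2\delta}{\dim D}.$$
So $(\ell-1)\dim D<j\ell^2$. In (ii) this says $p^2<8$, which is false. In (i) it says that $D_0$ is the disc.

In that last case, take five consecutive members $s_1,\dots,s_5$ of one chain from §3, and a member $t$ of the other. The elements $\rho(s_it^{-1})$ preserve every factor. On each factor they define a homomorphism $\mathrm{Br}_6\to\mathrm{PSL}_2(\mathbb R)\subset\mathrm{GL}_3(\mathbb C)$. By Formanek's theorem its image is solvable, so it kills the perfect group $\mathrm{Br}_6'$. Hence $\rho(s_1)=\rho(s_2)$, and $\rho(\pi)$ is cyclic. This contradicts §6.1. ∎

We may now assume that $D$ is irreducible. Indeed, we will find that each factor has dimension $N$, so there is only one.

### 6.3. The possible domains

An irreducible domain parametrizes polarized complex Hodge structures on a standard representation $\mathbb C^r$, as follows.

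| Type | $\dim D$ | $r$ | Hodge numbers |
|---|---|---|---|
| $\mathrm I_{p,p'}$, $p\le p'$ | $pp'$ | $p+p'$ | $(p,p')$ |
| $\mathrm{II}_p$, $p\ge5$ | $p(p-1)/2$ | $2p$ | $(p,p)$ |
| $\mathrm{III}_p$, $p\ge3$ | $p(p+1)/2$ | $2p$ | $(p,p)$ |
| $\mathrm{IV}_p$, $p\ge3$ | $p$ | $p+2$ | $(1,p,1)$ |
| $E_6$ | 16 | 27 | $(1,16,10)$ |
| $E_7$ | 27 | 56 | $(1,27,27,1)$ |

We treat $\mathrm I_{2,2}$ as $\mathrm{IV}_4$. The group $\operatorname{Aut}(D)$ is connected except in types $\mathrm I_{p,p}$ and IV. In type IV the whole group acts projectively on $\mathbb C^r$. By Lemma 8 and §6.1, we obtain an irreducible representation $\pi\to\mathrm{PGL}_r(\mathbb C)$.

*The exceptional types do not occur.* We have $N\le12$ if $\kappa=3$, and $N\le20$ if $\kappa=4$. So for these types $\dim D\le N$ implies $r<R$. By Lemma 7 and Proposition 6, a meridian acts by a scalar multiple of an operator $T$ with $\operatorname{rank}(T-1)=1$.

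The exceptional groups contain no such element. Every root is the difference of at least six disjoint pairs of weights of $\mathbb C^r$. So a noncentral semisimple element has no eigenspace of codimension one. A nonzero nilpotent element has rank at least that of a root vector, which is at least six.

*The classical types.* Here $r\le\dim D+2\le N+2<a^n$. By Theorem 2 the representation is some $\mathbb P(H_\zeta)$, so $m\le N+2$.

The sequence $(c_j)$ is symmetric and unimodal, and its last nonzero term has index $(n+1)(d-2)=2d+\kappa-4$. If $\kappa>4$, then $c_{2d}\ge c_1\ge3$, and (8) gives $m\ge N+3$. This contradiction proves part 1.

Now let $\kappa\in\{3,4\}$. The map $f$ puts a polarized variation on the irreducible local system $H_\zeta$. By uniqueness it is the geometric one. By (H3), the possible Hodge numbers are the following, up to reversal.

| $(n,d)$ | $N$ | Hodge numbers |
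|---|---|---|
| $(2,5)$ | 12 | $(1,12)$, $(3,10)$, $(6,6)$ |
| $(4,3)$ | 10 | $(1,10)$, $(5,5)$ |
| $(2,6)$ | 19 | $(1,19,1)$, $(3,18)$, $(6,15)$, $(10,10)$ |
| $(3,4)$ | 19 | $(1,19,1)$, $(4,16)$, $(10,10)$ |
| $(5,3)$ | 20 | $(1,20,1)$, $(6,15)$ |

The bound $\dim D\le N$ leaves only the first entry of each row, and type $\mathrm{II}_5$ for cubic threefolds. In the latter case the local system is $H_1$, so meridians act by transvections of rank one. These do not lie in $\mathbb C^*\cdot\mathrm{SO}_{10}(\mathbb C)$, so that case is impossible.

Thus $\zeta$ is determined, $\dim D=N$, and $f$ is the map to $\mathbb P(H_\zeta)$ given by the first Hodge line. The domain is determined too. For $\kappa=3$ it is the ball of the invariant Hermitian form. For $\kappa=4$ it is the component containing the image in the positive locus of a quadric, and this quadric is the Zariski closure of the image. This proves part 2.

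### 6.4. Plane quintics

Here the representation is $V_q$ with $q$ of order 5, and it preserves a Hermitian form of signature $(1,12)$.

Take the path $(1,2),(1,3),(2,4)$ in $I_-$ and its mirror image in $I_+$. For each path, the corresponding minor of $G$ is $(q^4-1)/(q+1)\ne0$. So its three vectors $v_i$ span a nondegenerate subspace of dimension three. The three generators act irreducibly on this subspace and trivially on its orthogonal complement. The two subspaces are orthogonal, so one of them is definite. The corresponding subgroup is relatively compact.

This subgroup is infinite. Indeed, by the Shephard–Todd classification, no finite irreducible reflection group of rank three is generated by reflections of order 5. It injects into $\mathrm{PU}(1,12)$, so the monodromy is not discrete. This proves part 3. ∎

## 7. Proof of Theorem 3

A map as in the theorem gives a period map to Siegel space, with $\rho:\pi\to\mathrm{PSp}_{2g}(\mathbb Z)$. Since $n$ is even, $2g_0=m$, and $H_1$ is the only $H_\zeta$ of rank $m$.

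Suppose all composition factors of $\mathbb C^{2g}$ are one-dimensional. Then $\rho$ kills the image of the perfect group $B'$, so it factors through the finite group $H_1(U,\mathbb Z)$. Bounded holomorphic functions on a finite cover of $U$ are constant, so the map is constant.

By Theorem 2, a nonconstant map therefore has $g=g_0$ and $\rho\cong\mathbb P(H_1)$. A lift of a meridian to $\mathrm{Sp}_{2g}(\mathbb Z)$ is then plus or minus a transvection. Choosing the transvections lifts $\rho$ to a unimodular symplectic local system $\Lambda$ with $\Lambda\otimes\mathbb C\cong H_1$. Hence $\Lambda\otimes\mathbb Q\cong H^{n-1}(X,\mathbb Q)$.

By Beauville [Be], the monodromy group of $H^{n-1}(X,\mathbb Z)$ is either the full symplectic group or the stabilizer of a quadratic form modulo 2. It acts irreducibly modulo every prime. So its invariant lattices are all homothetic, and $\Lambda\cong H^{n-1}(X,\mathbb Z)$.

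The two variations of Hodge structure agree by uniqueness. The two unimodular symplectic forms agree up to sign by Schur's lemma, and positivity fixes the sign. So the map sends $X$ to the principally polarized abelian variety $J(X)$. ∎
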